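\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Had}{\operatorname{Had}}

\begin{document}

\title{\bf\Large Scissors Congruence with Topological Balls:\\
Hilbert's Third Problem and the Cubing of the Ball
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 52B45; Secondary 28A75, 46E35, 57Q40.
\endgraf {\it Key words and phrases.} Scissors congruence, Hilbert's third
problem, characteristic function, maximal regularity, finite perimeter.}}
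\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
This article proves that, for $n\ge3$, any two convex bodies of equal volume
in $\rn$ can be cut into finitely many topological balls which correspond to
each other under translations. Thus the planar theorem of Dubins, Hirsch, and
Karush fails in every higher dimension. For two polytopes, such as a cube and
a regular tetrahedron, and with rotations allowed, the balls can be chosen to
have finite surface area and characteristic functions of maximal regularity.
The pairs of polytopes for which translations suffice are characterized.}
\end{minipage}
\end{center}

\section{Introduction}

Dissection into congruent pieces is the oldest way of comparing volumes, and
its power depends on the regularity required of the pieces. Two polygons of
equal area can be cut into pairwise congruent polygons. In answer to Hilbert's
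third problem, Dehn \cite{De} showed that a cube and a regular tetrahedron
cannot be cut into pairwise congruent polyhedra. Dubins, Hirsch, and Karush
\cite{DHK} allowed the scissors to follow arbitrary Jordan curves. We state
their notion in $\rn$, adding the requirement that boundaries be null sets so
that volume is preserved.

\begin{definition}\label{def-sc}
A \emph{cell} is a subset of $\rn$ which is homeomorphic to $[0,1]^n$ and
whose boundary has Lebesgue measure zero. Two sets $A,B\subset\rn$ are
\emph{scissors congruent} if there exist cells $A_1,\dots,A_m$ and isometries
$g_1,\dots,g_m$ such that $A=\bigcup_jA_j$, $B=\bigcup_jg_jA_j$, and in each
union the interiors are pairwise disjoint.
\end{definition}

By \cite{DHK}, a disc in the plane is scissors congruent to no convex body
other than its translates. For rough pieces such obstructions disappear.
Laczkovich \cite{La90,La92} proved that any two convex bodies of equal volume
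are equidecomposable by translations. Grabowski, M\'ath\'e, and Pikhurko
\cite{GMP} obtained measurable pieces, which settled Wagon's measurable
version of Hilbert's third problem \cite[Question 3.14]{Wa}, and Marks and
Unger \cite{MU} obtained Borel pieces. M\'ath\'e, Noel, and Pikhurko
\cite{MNP} found pieces whose boundaries have Minkowski dimension less than
$n$. Recently Unger, Varadarajan, and Weilacher \cite{UVW} squared the circle
with $G_\delta$ pieces.

These results give exact partitions, with no boundary ignored, but their
pieces are not known to be connected or to have finite perimeter. To the best
of our knowledge, the following two questions have remained open. Is a cube in
$\mathbb R^3$ scissors congruent to a ball, or to a regular tetrahedron? Does
Dehn's theorem survive for pieces of finite surface area?

We measure regularity as Yuan, Sickel, and Yang \cite{YSY} do, by the size of
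the $\delta$-neighborhoods of the boundary, localized to every place and
scale. A compact set $K$ is said to satisfy $(N_d)$ if
\[
 |K^\delta\cap B(x,r)|\le C\,\delta^{n-d}r^d,
 \qquad x\in\rn,\quad 0<\delta\le r. \tag{$N_d$}
\]
If $E$ is bounded and $\partial E$ satisfies $(N_{n-1})$, then
$\mathcal H^{n-1}(\partial E)<\infty$ and $E$ has finite perimeter. If $E$ is
also a cell, then $\one_E$ has \emph{maximal regularity}
\cite[Definition 4.8 and Corollary 4.18]{YSY}. In particular, like the
characteristic function of a cube, it belongs to the Besov-type spaces
$B^{1/p,\tau}_{p,\infty}(\rn)$ for $p\in[1,\infty)$ and
$\tau\in[0,\frac{n-1}{np}]$.

We answer both questions. Let $n\ge3$.
\begin{itemize}
\item Any two convex bodies of equal volume are scissors congruent by
translations; see Theorem \ref{convex}.
\item Any two polytopes of equal volume are scissors congruent with pieces
whose boundaries satisfy $(N_{n-1})$. Translations suffice for this if and
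only if the signed facet areas agree in every direction; see Theorem
\ref{poly}.
\item For a ball and a polytope, pieces of finite perimeter are impossible;
see Proposition \ref{nec}.
\end{itemize}

The proof starts from the localized count of boundary cubes used in
\cite[Theorem 4.17]{YSY}. In any cube, a Lipschitz boundary meets only about
$\lambda^{1-n}$ of the $\lambda^{-n}$ subcubes of relative size $\lambda$.
Hence the difference of two bodies of equal volume can be traded for
comparatively few differences of smaller bodies. Iteration pushes the
difference to infinity, as in Hilbert's hotel. The unused subcubes leave room
to route all the small bodies with finitely many translations, along a network
whose limit set again satisfies a localized estimate $(N_d)$. Since $n\ge3$,
bodies sharing a translation can then be joined by thin tubes into one cell.

Several ingredients have earlier models. Transport along a graph of finitely
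many translations underlies \cite{MU}, and algebraic translations appear in
\cite{MU2}. Lemma \ref{ren-poly} is a translative form of Sydler's observation
\cite{Sy} that a polyhedron can be reassembled into a cube and $m$ copies of
itself scaled by $1/m$. The crosses in Section \ref{sec-hotel} are a standard
device from the theory of graph minors. Lemma \ref{tree} is the usual reason
why the solid Alexander horned sphere is a ball, and Proposition
\ref{cellulate} is a noncompact version of the ball coverings of \cite{KT}.

Section \ref{sec-pre} collects the tools. In Section \ref{sec-ren} we pass
from one scale to the next, and in Section \ref{sec-hotel} we route the
resulting small bodies. Section \ref{sec-cells} turns them into cells. The
main theorems are proved in Section \ref{sec-main}.

We close the introduction with some notation. Throughout, $n\ge3$. We write
$|E|$ for the Lebesgue measure, or for the cardinality if $E$ is finite,
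$K^\delta:=\{x:\operatorname{dist}(x,K)<\delta\}$, and $x=(x',x_n)$. The
standard basis is $e_1,\dots,e_n$. A \emph{box} is a product of nondegenerate
compact intervals. Convex polytopes are $n$-dimensional, and a \emph{polytope}
is a finite union of them. The symbol $a\lesssim b$ means $a\le Cb$. If $A$ is
the closure of its interior, then cells $A_j$ dissect $A$ as in Definition
\ref{def-sc} if and only if $\one_A=\sum_j\one_{A_j}$ almost everywhere.

\section{Polytopes and polyhedra}\label{sec-pre}

In this section we recall the classical theory of polytopes and some piecewise
linear (PL) topology. We then consider sets which are polyhedral away from a
small singular set.

\subsection{The polytope group}

Let $\cP$ be the abelian group generated by symbols $[E]$, where $E$ is a
convex polytope, subject to $[E+x]=[E]$ and to $[E]=[E']+[E'']$ whenever a
hyperplane cuts $E$ into $E'$ and $E''$. Every polytope $P$ has a class
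$[P]\in\cP$. For a unit vector $\nu$, let $\Had_\nu(P)$ be the area of the
facets of $P$ with outer normal $\nu$ minus the area of those with outer
normal $-\nu$.

\begin{proposition}\label{classical}
Let $P$ and $Q$ be polytopes.
\begin{itemize}
\item[\rm(i)] If $[P]=[Q]$, then $P$ and $Q$ are scissors congruent by
translations, with simplices as pieces. If $[P]-[Q]$ is a sum of terms
$[E]-[gE]$ with isometries $g$, the same holds with orientation-preserving
isometries in place of translations.
\item[\rm(ii)] An element of $\cP$ is zero if all its Hadwiger invariants
vanish. These are homomorphisms $\cP\to\mathbb R$, each positively homogeneous
of some degree $j\in\{1,\dots,n\}$. The invariant of degree $n$ is the volume,
those of degree $n-1$ are the $\Had_\nu$, and those of degree less than $n$
vanish on parallelotopes.
\end{itemize}
\end{proposition}

Part (i) combines the cancellation theorem of Hadwiger and Zylev with
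Gerling's theorem on mirror images; see \cite{Ha,Sa}. Part (ii) is due to
Jessen and Thorup \cite{JT} and Sah \cite{Sa}.

\subsection{Regular neighborhoods}

Let $M$ be a triangulated PL $n$-manifold, possibly with boundary. For a
simplex $\sigma$, let $H_\sigma$ be the star of its barycenter in the second
barycentric subdivision. For a subcomplex $X$, let
$N(X):=\bigcup_{\sigma\subset X}H_\sigma$. The following facts are standard;
see \cite[Chapters 3 and 6]{RS}.
\begin{itemize}
\item[(P1)] The $H_\sigma$ are PL $n$-balls covering $M$. For $\sigma\ne\tau$,
the set $H_\sigma\cap H_\tau$ is a PL $(n-1)$-ball if one simplex is a face of
the other, and is empty otherwise.
\item[(P2)] If $X$ is a PL ball, so is $N(X)$. The closure of $M\setminus N(X)$
in $M$ is a PL manifold, and $M\setminus X$ retracts onto it by a map which
keeps each point in its simplex. By moving the vertices of the second
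subdivision towards $X$, one can fit $N(X)$ into any given neighborhood of $X$
without affecting these properties.
\item[(P3)] Let $\Delta_0,\dots,\Delta_l$ and $\Delta_0',\dots,\Delta_l'$ be
disjoint PL $(n-1)$-balls in the boundaries of PL $n$-balls $B$ and $B'$,
respectively. Every PL homeomorphism $\Delta_0\to\Delta_0'$ extends to a PL
homeomorphism $B\to B'$ mapping each $\Delta_j$ onto $\Delta_j'$.
\item[(P4)] If $M$ is a PL ball, of any positive dimension, and
$X\subset\partial M$, then the closure of $M\setminus N(X)$ is a PL ball.
\end{itemize}
To see (P4), use the uniqueness of regular neighborhoods to assume that $M$ is
triangulated as the cone over $\partial M$, that $X$ is full, and that
$N(X)=\{f\le\frac12\}$. Here $f$ is the simplicial function equal to $0$ at
the vertices of $X$ and to $1$ at all other vertices. Then $\{f\ge\frac12\}$
is a cone with the same apex over a PL sphere.

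\subsection{Polyhedra with a singular set}

Let $K\subset\rn$ be nonempty, compact, and totally disconnected. A finite
union of such sets is of the same kind. We use two facts from general
topology \cite{HW}.
\begin{itemize}
\item[(K1)] A connected $m$-manifold stays connected when a closed subset of
topological dimension at most $m-2$ is removed.
\item[(K2)] The diameters of the connected subsets of $K^\eta$ tend to zero
uniformly as $\eta\to0$.
\end{itemize}

\begin{definition}
A \emph{polyhedron off $K$} is a bounded set $Z\subset\rn\setminus K$ which is
the union of a family of simplices that is locally finite in $\rn\setminus K$.
\begin{itemize}
\item[(i)] $Z$ is \emph{well connected} if it is connected and, for any
$x\in K$ and $\varepsilon>0$, there exists $\eta>0$ such that any two points
of $Z\cap B(x,\eta)$ are joined by a path in $Z\cap B(x,\varepsilon)$.
\item[(ii)] $Z$ has \emph{bounded type} if it meets each Whitney cube of
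$\rn\setminus K$ in a union of boundedly many simplices. A triangulation has
bounded type if each Whitney cube meets boundedly many of its simplices.
\end{itemize}
\end{definition}

By (K2) and local finiteness, simplices which come close to $K$ are small.
Bounded type persists when $K$ is enlarged and when $Z$ and $K$ are translated
together, because each new Whitney cube is covered by boundedly many old ones.
Finitely many polyhedra of bounded type are subcomplexes of one triangulation
of bounded type. Indeed, cut each Whitney cube by boundedly many hyperplanes
adapted to these polyhedra and to the neighboring cubes, take common
refinements on shared faces, and subdivide barycentrically.

\begin{lemma}\label{regular}
Let $K$ satisfy $(N_d)$ with $d<n-1$, and let $E$ be the closure of a
polyhedron off $K$ of bounded type. Then $\partial E$ satisfies $(N_{n-1})$.
\end{lemma}

\begin{proof}
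Let $\delta\le r$. In each Whitney cube, $\partial E$ lies in boundedly many
hyperplanes. Only the cubes meeting $B(x,2r)$ matter. Boundedly many of them
have side larger than $r$, and by $(N_d)$ at most $C(r/\ell)^d$ of them have a
given side $\ell\le r$. The cubes of side less than $\delta$ lie in
$K^{C\delta}$. Summing over dyadic $\ell$, we obtain
\[
 |(\partial E)^\delta\cap B(x,r)|\lesssim \delta r^{n-1}
 +\sum_{\delta\le\ell\le r}\Big(\frac r\ell\Big)^d\delta\,\ell^{n-1}
 +\delta^{n-d}r^d\lesssim\delta r^{n-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{span}
Let $Z$ be a well connected, triangulated polyhedron off $K$. Let $\mathcal G$
be one of the following graphs:
\begin{itemize}
\item[\rm(i)] the graph of edges of $Z$, with some disjoint compact connected
subcomplexes contracted to vertices;
\item[\rm(ii)] if $Z$ is an $n$-manifold, the graph of $n$-simplices, two of
which are adjacent if they share a facet.
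\end{itemize}
Then $\mathcal G$ has a rooted spanning tree whose infinite rays from the root
converge to pairwise distinct points of $K$.
\end{lemma}

\begin{proof}
The graph is connected and locally finite. By (K2), each ray converges to a
point of $K$. If two rays converge to $x$, they are joined by paths in $Z$
arbitrarily close to $x$. These yield paths in $\mathcal G$ avoiding any given
finite set, so the two rays belong to the same end. By Halin's theorem
\cite{Hal}, $\mathcal G$ has a rooted spanning tree containing exactly one ray
from the root in each end.
\end{proof}

\section{Renormalizable families}\label{sec-ren}

Here we express a difference of bodies through a controlled number of smaller
differences, using only translations from a finitely generated group.

Let $\beta\in(2,3)$ be the solution of $\beta=2+\beta^{-40}$. For a finite set
$G\subset\rn$ containing $e_1,\dots,e_n$, put
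\[
 S:=\{0\}\cup\{\pm\beta^{-j}u:\ u\in G,\ 0\le j\le40\},
\]
and let $\Gamma$ be the group generated by $S$. Since
$\beta^{-40-j}=\beta^{1-j}-2\beta^{-j}$, we have
$\beta^{-1}\Gamma\subset\Gamma$ and $\beta^{-40}S\subset S+S+S$. Hence, with
$\lambda:=\beta^{-40N}$ and $N\in\mathbb N$,
\begin{equation}\label{words}
 \text{every element of $\lambda S$ is a sum of $3^N$ elements of $S$,}
 \qquad\text{whereas}\qquad \lambda^{-1/8}\ge32^N.
\end{equation}

A \emph{column} is a set $\{x:\ x'\in I',\ a\le x_n\le u(x')\}$, where
$I'\subset\mathbb R^{n-1}$ is a box and $u>a$ is Lipschitz. Columns are the
closures of the elementary Lipschitz domains considered in \cite{YSY}. A
\emph{body} is a convex polytope or a column, and only one of the two kinds
occurs at a time. A \emph{cut} divides a body into two bodies by a hyperplane.
For columns we admit only the hyperplanes $x_j=c$ with $j<n$, and $x_n=c$ with
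$a<c<\min u$.

A \emph{chain} is a formal finite sum $z=\sum\pm E$ of bodies. We write $D_tz$
for the chain obtained by replacing each $E$ with $tE$, and use the same
symbol on $\cP$. The \emph{elementary chains} are $\pm(E-E'-E'')$, where a cut
divides $E$ into $E'$ and $E''$, and $E-(E+\gamma)$. The vector $\gamma$ is
called the \emph{shift}.

\begin{definition}\label{def-ren}
Let $\theta>0$. A family $\cF$ of chains with boundedly many terms is
\emph{$\theta$-renormalizable} if there exist $G$ and $R_0$ such that, for
every sufficiently large $N$, each $z\in\cF$ can be written as
\begin{equation}\label{ren}
 z=\sum_{i=1}^bD_\lambda z_i+\sum_jw_j,\qquad z_i\in\cF,\quad
 b\le\lambda^{-\theta}.
\end{equation}
Here all bodies lie in $[-R_0,R_0]^n$, and the $w_j$ are boundedly many
elementary chains with shifts in a finite subset of $\Gamma$. The bound and the
finite subset may depend on $N$ but not on $z$.
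\end{definition}

For $\Lambda>0$, let $\mathcal E_\Lambda$ be the set of columns with
$I'\subset[0,1]^{n-1}$, $a=0$, $u\le2+\sqrt n\Lambda$, and Lipschitz constant
at most $\Lambda$.

\begin{lemma}\label{ren-col}
The family $\{E-F:\ E,F\in\mathcal E_\Lambda,\ |E|=|F|\}$ is
$\theta$-renormalizable for every $\theta>n-1$.
\end{lemma}

\begin{proof}
Let $G:=\{e_1,\dots,e_n\}$. Cut $E$ by the hyperplanes
$x_j\in\lambda\mathbb Z$, $j<n$, and cut each resulting column by all
admissible hyperplanes $x_n\in\lambda\mathbb Z$. After a bounded shift in
$\lambda\mathbb Z^n\subset\Gamma$, every part belongs to
$\lambda\mathcal E_\Lambda$. Each part is then the cube $[0,\lambda]^n$,
except for $O(\lambda^{1-n})$ parts at the top or at the side walls of $E$.

Do the same for $F$ and cancel as many cubes as possible. Since $|E|=|F|$,
there remain two lists of $O(\lambda^{1-n})$ bodies with equal total volume.
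Take one body from each list. If their volumes differ, cut the larger one by a
hyperplane $x_1=c$ so that one part has the volume of the smaller one, and
return the other part to its list. This produces a pair $\lambda E_i$,
$\lambda F_i$ of equal volume and shortens the lists. After
$O(\lambda^{1-n})$ rounds both lists are empty, which gives \eqref{ren}.
\end{proof}

\begin{lemma}\label{ren-poly}
Let $\xi\in\cP$ have volume zero and satisfy $\Had_\nu(\xi)=0$ for all $\nu$.
Then $\xi$ is the class of a member of a finite family of chains of convex
polytopes which is $\theta$-renormalizable for every $\theta>n-2$.
\end{lemma}

\begin{proof}
Every root $\zeta$ of $\zeta^{41}=2\zeta^{40}+1$ satisfies
$|\zeta|\le2+|\zeta|^{-40}$, and hence $|\zeta|\le\beta$. Therefore
\[
 p(t):=\prod_{j=1}^{n-2}\prod_\zeta(t-\zeta^j)
\]
is a monic integer polynomial, of degree $q$ say, whose roots have modulus at
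most $\beta^{n-2}$. A Hadwiger invariant of degree $j$ of $p(D_\beta)\xi$
equals $p(\beta^j)$ times that of $\xi$. By Proposition \ref{classical}(ii),
$p(D_\beta)\xi=0$.

Choose chains $z_l$ of class $D_\beta^l\xi$, $0\le l<q$, and let $c=(c_{lk})$
be the companion matrix of $p$. Then each
$z_l-\sum_kc_{lk}D_{1/\beta}z_k$ has class zero, so it is a finite sum of
elementary chains. Let $G$ consist of $e_1,\dots,e_n$ and all shifts in these
$q$ sums, and let $[-R_0,R_0]^n$ contain all bodies involved. Iterating, we
find that
\[
 z_l-\sum_k(c^{40N})_{lk}\,D_\lambda z_k
\]
is a finite sum of elementary chains with bodies in $[-R_0,R_0]^n$ and shifts
in $\Gamma$. The entries of $c^{40N}$ are $O(N^q\lambda^{2-n})$. Thus
$\cF:=\{\pm z_l\}$ is as required.
\end{proof}

\section{Transport by finitely many translations}\label{sec-hotel}

Iterating \eqref{ren} involves infinitely many translations. In this section
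we replace them by finitely many, while keeping the bodies apart.

\begin{definition}
A \emph{hotel} for a chain $z$ consists of rooms and moves. The \emph{rooms}
are countably many disjoint closed cubes parallel to the axes, of which only
finitely many exceed any given size. Each room contains one body in its
interior. A \emph{move} translates a body, called its \emph{parcel}, from one
room to another.

The parcels leaving a room are either its body alone or the two parts of a cut
of its body, and the same holds for the arriving parcels, with two exceptions.
For each positive term $E$ of $z$ there is one room, an \emph{entrance}, at
which nothing arrives. For each negative term $-E$ there is one room, an
\emph{exit}, from which nothing leaves. In both cases the body of the room is
a translate of $E$.
\end{definition}

\begin{proposition}\label{hotel}
Let $\cF$ be $\theta$-renormalizable, with $d:=\theta+\frac18<n$. There exist
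a cube $V_0$ and a finite set $S^*\subset\rn$ such that every $z\in\cF$ has a
hotel in the interior of $V_0$ whose moves are translations by vectors of
$S^*$. The closure $K$ of the set of vertices of the rooms is totally
disconnected and satisfies $(N_d)$. If $\cF$ is finite, the bodies and parcels
fall into finitely many homothety classes.
\end{proposition}

\begin{proof}
A set is called $S$-connected if any two of its points are joined within it by
a path with steps in $S$. Put $C_S:=\sum_{s\in S}|s|$. If
$\gamma=\sum_sa_ss$ with integers $a_s\ge0$, then following
$\sum_s\lfloor ta_s\rfloor s$, $0\le t\le1$, one step at a time gives a path
from $0$ to $\gamma$ with $\sum_sa_s$ steps. It stays within distance $C_S$ of
the segment $[0,\gamma]$. Fix an integer $R>R_0+3C_S+2$, put $W:=[-R,R]^n$,
and let $N$ be large.

{\em Step 1. One scale.} Let $\Pi$ be the union of such paths from $0$ to the
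points of $\lambda S$. By \eqref{words}, we may assume $|\Pi|\lesssim3^N$. Put
$\kappa:=2(4R+1)^n|\Pi|$. The grid $\lambda\mathbb Z^n\cap[0,1]^n$ contains at
least $c\lambda^{-n}9^{-N}\ge\lambda^{-\theta}$ disjoint two-dimensional square
arrays of $(\kappa+1)^2$ adjacent points. For $i\le\lambda^{-\theta}$ and
$t\in\{0,\dots,\kappa\}$, let $X_{i,t}$ be the union of the $t$-th row and the
$t$-th column of the $i$-th array, and put
\[
 Y_{i,t}:=X_{i,t}+\Pi\subset\Gamma.
\]
Each $Y_{i,t}$ is $S$-connected, because $\Pi$ is $S$-connected and contains
$0$ and all $\pm\lambda e_j$. Since $X_{i,t}$ meets $X_{i,t'}$, we also have
\begin{equation}\label{touch}
 Y_{i,t}\cap(Y_{i,t'}+\lambda s)\ne\emptyset
 \qquad\text{for all $t,t'$ and all $s\in S$}.
\end{equation}

Consider the triples $(i,t,h)$ with $h\in Y_{i,t}$. By \eqref{words}, their
number is at most $C\lambda^{-\theta}27^N\le\lambda^{-d}$. The cubes
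$h+\lambda W$ lie in the interior of $W$. Each grid point belongs to at most
two sets $X_{i,t}$, so the cube of a triple meets the cubes of at most
$\kappa$ triples, itself included. We can therefore choose colors
$c(i,t,h)\in\{1,\dots,\kappa\}$ greedily such that distinct triples of the
same color have disjoint cubes. From now on $N$ is fixed.

{\em Step 2. The tree of chains.} Fix points $h_i\in Y_{i,0}$, and fix one
identity \eqref{ren} for each member of $\cF$. Starting from
$z_\emptyset:=z$, we obtain chains $z_v$ indexed by finite words $v$. Let
$z_{vi}'$ be the chain $D_\lambda z_{vi}$ with every body translated by $h_i$.
After adding the shifts by $\pm h_i$ and breaking all shifts into steps as
above, we have
\begin{equation}\label{identity}
 -z_v+\sum_iz_{vi}'+\sum_jw_{v,j}=0,
\end{equation}
where all shifts lie in $S\setminus\{0\}$ and all bodies lie in the interior
of $W$. The terms of $z_v$ and the elementary chains $w_{v,j}$ are called the
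\emph{stations} of $v$. Their number is bounded by some $L$ independent of $z$
and $v$. Label them by distinct numbers $r\in\{1,\dots,L\}$.

{\em Step 3. The network.} A \emph{sheet} is a pair
$\pi=(r,t)\in\{1,\dots,L\}\times\{0,\dots,\kappa\}$. Choose points $p_\pi$ for
which the cubes $p_\pi+W$ are disjoint, and let $V_0$ contain these cubes in
its interior. Let $S^*$ be the set of all $p_{\pi'}-p_\pi+s$ with $s\in S$.
Put $\Sigma_\emptyset(\pi):=\{p_\pi\}$ and, if $v$ has length $m$,
\begin{equation}\label{network}
 \Sigma_{vi}(r,t):=\bigcup_{h\in Y_{i,t}}
 \Big[\Sigma_v\big(r,c(i,t,h)\big)+\lambda^mh\Big].
\end{equation}
The cubes $g+\lambda^mW$, where $g\in\Sigma_v(\pi)$ and $v$ has length $m$,
are the \emph{windows} of generation $m$. We claim the following.
\begin{itemize}
\item[(a)] For all $\pi,\pi'$ and $s\in S$, there exist $g\in\Sigma_v(\pi)$
and $g'\in\Sigma_v(\pi')$ with $g'+\lambda^ms-g\in S^*$.
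\item[(b)] Each $\Sigma_v(\pi)$ is $S^*$-connected.
\item[(c)] Windows of generation $m$ with distinct $(v,\pi,g)$ are disjoint.
Every window of generation $m+1$ lies in one of them. Each of them contains at
most $\lambda^{-d}$ windows of generation $m+1$, and none if $\pi=(r,0)$.
\end{itemize}
Claims (a) and (b) are clear for $m=0$. Assume them for $v$. To prove (a) for
$vi$, use \eqref{touch} to choose $h\in Y_{i,t}$ and $h'\in Y_{i,t'}$ with
$h=h'+\lambda s$. Then
$(g'+\lambda^mh')+\lambda^{m+1}s-(g+\lambda^mh)=g'-g$, and it remains to apply
(a) for $v$ with the vector $0$. By (a) for $v$, the sets in \eqref{network}
belonging to two points $h$ and $h+s$ of $Y_{i,t}$ are joined by a step in
$S^*$. This proves (b) for $vi$. Finally, the windows placed by
\eqref{network} in a window of the sheet $(r,c)$ correspond to triples of color
$c$, and there is no color $0$. So (c) follows by induction from Step 1.

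{\em Step 4. Rooms and moves.} The station of $v$ with label $r$ owns the
windows $g+\lambda^mW$, $g\in\Sigma_v(r,0)$. By (c), all owned windows, of all
generations, are disjoint. The \emph{main body} of a station $\pm E$,
$\pm(E-E'-E'')$, or $E-(E+s)$ is $E$. Its position in the window
$g+\lambda^mW$ is $\lambda^mE+g$.

Every occurrence of a body $F$ in \eqref{identity} belongs to a station of
$v$ or of some $vi$. For each occurrence there exist a sheet $\pi$ and a
vector $s\in S$ with the following property: for every $g\in\Sigma_v(\pi)$,
the set $\lambda^m(F-s)+g$ is the main body of that station, or a part of its
cut, positioned in one of its windows. Indeed, if the station has label $r$,
take $\pi=(r,0)$ for a station of $v$, and $\pi=(r,c(i,0,h_i))$ for a station
of $vi$. We have $s=0$ except for the negative occurrence $F=E+s$ in
$E-(E+s)$.

Since the sum \eqref{identity} vanishes, the negative occurrences of each body
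can be paired with its positive occurrences. By (a), each pair yields a move
from $\lambda^m(F-s)+g$ to $\lambda^mF+g'$ by a vector of $S^*$. It leaves a
window of the station of the negative occurrence and arrives in a window of
the station of the positive one.

A station $\pm(E-E'-E'')$ now receives $E$ and sends off its two parts, or
conversely. Every other station receives its main body and sends it off,
except that the positive terms of $z_\emptyset$ only send and the negative
ones only receive. Thus at most three points are marked in the set
$\Sigma_v(r,0)$ of a station. In a spanning tree of this set, which exists by
(b), join them to a common center by paths, possibly trivial, which meet only
at the center. The windows on these paths are the rooms. Put the main body in
the central room, put the corresponding parcel in the other rooms of each
path, and add the moves along the paths, towards the center for arriving
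parcels and away from it for leaving ones. This is a hotel for $z$. The
assertion on homothety classes is clear.

{\em Step 5. The set $K$.} For every $m$, the set $K$ is covered by finitely
many points and by the disjoint closed windows of generation $m$. Hence it is
totally disconnected. Now let $\delta\le r\le1$, and choose $j\le m$ with
$\lambda^j$ comparable to $r$ and $\lambda^m$ comparable to $\delta$. By
disjointness, $B(x,2r)$ meets boundedly many windows of generation $j$ and
boundedly many rooms of earlier generations. By (c), a window of generation
$j$ contains $O(\lambda^{-(m-j)d})$ windows of generations $j,\dots,m$. Thus
$K\cap B(x,2r)$ is covered by $O((r/\delta)^d)$ sets of diameter $O(\delta)$.
Since $K$ is bounded, this gives $(N_d)$ and completes the proof of
Proposition \ref{hotel}.
\end{proof}

\section{From parcels to cells}\label{sec-cells}

We first give a criterion for a set to be a finite union of cells. Afterwards
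we join the parcels of a hotel by tubes and apply the criterion to what is
left.

\subsection{Trees of balls}

Let $K$ be nonempty, compact, and totally disconnected. Consider a bounded
family of PL $n$-balls $B_v\subset\rn\setminus K$, locally finite in
$\rn\setminus K$ and indexed by the vertices of a rooted tree. Assume that two
distinct balls meet in a PL $(n-1)$-ball if their indices are adjacent, and
are disjoint otherwise. The \emph{branch} at $v$ is the union of the balls of
$v$ and of its descendants. By (K2), its diameter tends to zero as the depth
of $v$ grows, so every infinite ray has a limit in $K$. We call the family a
\emph{tree of balls} if distinct rays from the root have distinct limits.

\begin{lemma}\label{tree}
The closure $C$ of the union of a tree of balls is homeomorphic to $[0,1]^n$,
and $\partial C\setminus K$ is well connected.
\end{lemma}

\begin{proof}
Assign the cube $[0,1]^n$ to the root. If the cube $I_v$ is assigned to $v$,
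assign to the children $w$ of $v$ disjoint cubes $I_w\subset I_v$ of at most
half its size, which stand on the bottom face of $I_v$ and avoid its other
faces. Let $B_v'$ be the closure of $I_v\setminus\bigcup_wI_w$. These are PL
balls with the same intersection pattern as the $B_v$. Their union is
$[0,1]^n$ with one boundary point removed for each ray from the root.

By (P3) and induction on the depth, there are homeomorphisms $B_v\to B_v'$
which agree on the intersections. The points of $C\cap K$ are exactly the
limits of the rays, so we obtain a bijection $C\to[0,1]^n$. It is continuous
at the limit of a ray, because for every $v$ on the ray the closure of the
branch at $v$ is a neighborhood of this limit in $C$ and is mapped into $I_v$.
Hence it is a homeomorphism. The last assertion follows from (K1), applied to
connected open subsets of the sphere $\partial C$, whose dimension is
$n-1\ge2$.
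\end{proof}

\begin{proposition}\label{cellulate}
Let $|K|=0$, and let $M$ be a well connected polyhedron off $K$ which is a PL
$n$-manifold. Then $\overline M$ can be dissected into $n+1$ cells. They are
closures of polyhedra off $K$, which have bounded type if $M$ has.
\end{proposition}

\begin{proof}
Triangulate $M$, with bounded type if possible, and give $H_\sigma$ the color
$\dim\sigma$. We show by induction on $i\in\{0,\dots,n+1\}$ that $M$ is the
union of a locally finite family of colored PL balls with disjoint interiors
such that each color less than $i$ forms a tree of balls and each other color
consists of disjoint balls. The balls will be subcomplexes of the $(2i+2)$-th
barycentric subdivision. For $i=0$ this is (P1), and for $i=n+1$ it proves the
proposition, by Lemma \ref{tree}. Assume the statement for some $i\le n$.

{\em Step 1.} A \emph{tile} is a ball of color at least $i$, or the union of
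all balls of one color less than $i$. Let $Z$ be the union of the boundaries
of the tiles, with $K$ removed. Then $Z$ is well connected. Indeed, join two
points of $Z$ by a polygonal path in $M$, and replace each of its finitely
many passages through the interior of a tile by a path in the boundary of that
tile. If the original path stays near $x\in K$, so does the new one. This is
because the balls near $x$ are small and the finitely many other tiles have
well connected boundaries, by Lemma \ref{tree}.

{\em Step 2.} Apply Lemma \ref{span}(i) to $Z$, contracting the boundary of
each ball of color $i$. Let $X$ be the union of these balls and of the
vertices and edges of the spanning tree. Form $N(X)$ in the current
triangulation of $M$. It is the union of the sets $N(B)$, where $B$ has color
$i$, and of the sets $H_\sigma$, where $\sigma$ is one of the remaining
vertices or edges of $X$. By (P1), (P2), and the choice of the spanning tree,
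these sets form a tree of balls. They are the new balls of color $i$.

{\em Step 3.} Replace each ball $B$ of another color by the closure of
$B\setminus N(X)$. We have $X\cap B\subset\partial B$, and $N(X)\cap B$ is the
neighborhood $N(X\cap B)$ formed in $B$. So the result is a PL ball by (P4).
If two balls of the same color less than $i$ meet in an $(n-1)$-ball $\Delta$,
the relative interior of $\Delta$ lies in the interior of a tile and misses
$X$. By (P4) applied to $\Delta$, the two new balls still meet in an
$(n-1)$-ball. Hence the earlier trees of balls remain trees of balls, and the
induction is complete.
\end{proof}

\subsection{Exchanging two cavities}

The next result is the main step towards the theorems.

\begin{proposition}\label{exchange}
Let $\cF$ be $\theta$-renormalizable, with $d:=\theta+\frac18<n$. There exists
a cube $V$ with the following property. For every $z\in\cF$, one can place
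disjoint translates of its terms in the interior of $V$ such that, if $Z^+$
and $Z^-$ denote the unions of the positive and of the negative ones, then
$\overline{V\setminus Z^-}$ and $\overline{V\setminus Z^+}$ are scissors
congruent by translations.

If $\cF$ is finite, the bodies are convex polytopes, and $d<n-1$, then the
boundaries of all pieces can be made to satisfy $(N_{n-1})$.
\end{proposition}

\begin{proof}
We may assume $z\ne0$. Take $V_0$, $S^*$, the hotel, and $K$ from Proposition
\ref{hotel}. The set $K$ is null and misses the interiors of the rooms. Let
$Z^+$ and $Z^-$ be the unions of the bodies in the entrances and in the exits.

Number the at most two moves leaving each room, and likewise those arriving.
Divide the moves into at most $4|S^*|$ nonempty classes $\alpha$ according to
these two numbers and to the translation vector $s_\alpha$. Let $F_\alpha$ be
the union of the parcels of class $\alpha$ before the move. These parcels lie
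in distinct rooms, both before and after the move. The set $K_\alpha$ of
points at which infinitely many of them accumulate is contained in
$K\cap(K-s_\alpha)$.

{\em Step 1. Polyhedral models.} For a convex polytope $E$, put $E^*:=E$. For
a column $E$, let $E^*$ be the smallest box containing it. If $E\ne E^*$, call
$\{x\in E^*:x_n\ge u(x')\}$ the \emph{roof} of $E$. There is a bi-Lipschitz
homeomorphism of $\rn$ which maps $E^*$ onto $E$ and is supported in any
prescribed neighborhood of the roof. Indeed, on the vertical line over
$x'\in I'$ take the piecewise linear map which sends $\max u$ to $u(x')$ and
is the identity outside $[u(x')-\eta,\max u+\eta]$, and interpolate to the
identity within distance $\eta$ of $I'$.

Let $E'$ be $E$ or a part of a cut of $E$. Then $(E')^*\subset E^*$, and the
roof of $E'$, if there is one, lies in the roof of $E$. There is a nonempty
relatively open subset of $\partial E^*$, away from the roof, near which $E'$,
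$E$, and $E^*$ coincide with one half-space. We call it the \emph{attaching
set} of $E'$.

{\em Step 2. Trees.} Let $M_0$ be $V_0\setminus K$ with the interiors of the
models of the bodies of all rooms removed. This is a PL manifold. It is well
connected, by (K1) and by detours along the boundaries of the models.
Triangulate it and choose a spanning tree as in Lemma \ref{span}(ii).

For each parcel of $F_\alpha$, select an $n$-simplex with a facet that meets
the attaching set of the parcel in a relatively open set. Take the subtree
formed by the paths from the root to the selected simplices. Choose a point
inside each simplex of this subtree, inside each facet that it crosses, and in
each of the relatively open sets just mentioned. Joining these points by
segments within the simplices gives an embedded tree
$\cT_\alpha^+\subset M_0$. It meets $\partial M_0$ only in one leaf on each
parcel of $F_\alpha$. Construct $\cT_\alpha^-$ in the same way for the
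arriving parcels $F_\alpha+s_\alpha$.

Make all choices of points independently and uniformly at random. Since
$n\ge3$, any one of our random segments almost surely misses a given segment.
There are only countably many segments. We may therefore assume that all the
trees $\cT_\alpha^\pm$ are pairwise disjoint and that
\[
 \cT_\alpha^+\cap(\cT_\alpha^--s_\alpha)=\emptyset\qquad
 \text{for every $\alpha$}.
\]
By (K2), deep branches of these trees are small, and each of them reaches a
parcel. Hence $\cT_\alpha^+$ and $\cT_\alpha^--s_\alpha$ are closed in
$\rn\setminus K_\alpha$ and have disjoint neighborhoods there.

{\em Step 3. Tubes.} Subdivide $M_0$ so that the trees become subcomplexes,
and let $U_\alpha^\pm:=N(\cT_\alpha^\pm)$. By (P2), we can make these sets so
thin that they are pairwise disjoint, that
$U_\alpha^+\cap(U_\alpha^--s_\alpha)=\emptyset$, and that each of them meets
$\partial M_0$ only in one $(n-1)$-ball in the attaching set of each of its
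parcels. By (P1), each $U_\alpha^\pm$ is the union of a tree of balls. This
remains true when the models of its parcels are added as leaves.

Choose vectors $q_\alpha$ such that $V_0$ and the sets
$(V_0\cup(V_0-s_\alpha))+q_\alpha$ are pairwise disjoint. Let $V$ be a cube
containing all of them in its interior. It can be chosen independently of $z$.
Put
\[
 \widehat F_\alpha:=F_\alpha+q_\alpha,\qquad
 \widehat U_\alpha^+:=U_\alpha^++q_\alpha,\qquad
 \widehat U_\alpha^-:=U_\alpha^--s_\alpha+q_\alpha.
\]
The sets $U_\alpha^\pm$ and $\widehat U_\alpha^\pm$ are the \emph{tubes}. From
now on, the parcels of the $\widehat F_\alpha$ are counted as bodies together
with the bodies of the rooms.

The roofs of all these bodies avoid the tubes. Combine the homeomorphisms of
Step 1, taking their supports disjoint, away from the tubes, and with
diameters tending to zero. We obtain a homeomorphism $\Phi$ of $V$ which maps
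each model onto its body, fixes the tubes, and preserves null sets. By Lemma
\ref{tree}, the closures of the tubes and of the sets
$\widehat F_\alpha\cup\widehat U_\alpha^\pm$ are cells.

{\em Step 4. The complement.} Let
$K_1:=K\cup\bigcup_\alpha(K_\alpha+q_\alpha)$, and let $M_1$ be
$V\setminus K_1$ with the interiors of all models removed. As in Step 2, $M_1$
is a well connected PL manifold off $K_1$. Near each tube, it coincides with
the corresponding translate of $M_0$. By (P2), the closure $M$ in $M_1$ of the
complement of the tubes is therefore a PL manifold.

The manifold $M$ is well connected. Indeed, by (K1) a path in $M_1$ between
two points of $M$ can be moved off the core trees of the tubes, within any
neighborhood of the path. The retraction in (P2) then pushes it into $M$, and
near $K_1$ this retraction moves points by small amounts.

By (K1) again, $M\setminus K_2$ is well connected off the larger totally
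disconnected set
\[
 K_2:=K\cup\bigcup_\alpha\big[(K+q_\alpha)\cup(K-s_\alpha+q_\alpha)\big].
\]
Proposition \ref{cellulate} now dissects $\overline M$, and hence
$\Phi(\overline M)$, into $n+1$ cells.

{\em Step 5. The congruence.} Leave these $n+1$ cells in place. For each
$\alpha$, translate the closures of four further sets as follows:
\[
\begin{aligned}
 F_\alpha\cup U_\alpha^+&\longrightarrow
   \widehat F_\alpha\cup\widehat U_\alpha^+,&\qquad
 \widehat U_\alpha^+&\longrightarrow U_\alpha^+,\\
 \widehat F_\alpha\cup\widehat U_\alpha^-&\longrightarrow
   (F_\alpha+s_\alpha)\cup U_\alpha^-,&
 U_\alpha^-&\longrightarrow\widehat U_\alpha^-.
\end{aligned}
\]
These closures are cells by Step 3. Up to null sets, $\Phi(\overline M)$, the
tubes, and the sets $\widehat F_\alpha$ are covered exactly once, both before
and after the translations. The sets $F_\alpha$ cover exactly once the bodies
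of all rooms except the exits, and the sets $F_\alpha+s_\alpha$ those of all
rooms except the entrances. This is the required scissors congruence.

{\em Step 6. Regularity.} Under the additional assumptions, $\Phi$ is the
identity, and the bodies and parcels have boundedly many facets. The vertices
of a room belong to $K$, so a room meeting a Whitney cube of $\rn\setminus K$
has at least comparable size. As the rooms are disjoint, each Whitney cube
meets boundedly many of them. Thus $M_0$, $F_\alpha$, and $F_\alpha+s_\alpha$
have bounded type.

Use a triangulation of bounded type in Step 2. The trees have boundedly many
segments in each simplex, so the subdivision in Step 3 and the sets
$U_\alpha^\pm$ can be taken of bounded type as well. Then $M\setminus K_2$ has
bounded type, and every piece is the closure of a polyhedron off $K_2$ of
bounded type. Since $K_2$ satisfies $(N_d)$, Lemma \ref{regular} completes the
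proof of Proposition \ref{exchange}.
\end{proof}

\section{Necessary and sufficient conditions for scissors congruence}
\label{sec-main}

We begin with the obstructions which survive for pieces of finite perimeter.
Then we prove the two main theorems.

\subsection{Necessary conditions}

The following argument is the version for $BV$ functions of the classical
invariants of \cite{DHK,Ha}.

\begin{proposition}\label{nec}
Let $A_1,\dots,A_m$ be sets of finite perimeter and let $g_1,\dots,g_m$ be
isometries such that $\one_A=\sum_j\one_{A_j}$ and
$\one_B=\sum_j\one_{g_jA_j}$ almost everywhere. Let $B$ be a polytope.
\begin{itemize}
\item[\rm(i)] The set $A$ is not a Euclidean ball.
\item[\rm(ii)] If $A$ is a polytope and the $g_j$ are translations, then
$\Had_\nu(A)=\Had_\nu(B)$ for all $\nu$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the family of all spheres of a fixed radius, with their
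outer normals $\nu_\Sigma$, or the family of all hyperplanes with a fixed
normal $\nu_\Sigma=\nu$. For $f\in BV(\rn)$ put
\[
 J(f):=-\sum_{\Sigma\in\mathcal S}\int_\Sigma\nu_\Sigma\cdot dDf.
\]
Distinct members of $\mathcal S$ meet in $\mathcal H^{n-1}$-null sets, on
which $|Df|$ vanishes \cite[Lemma 3.76]{AFP}. Hence the sum converges
absolutely and $J$ is linear. In the first case $J$ is invariant under
isometries, vanishes on polytopes, and is positive on a ball of the fixed
radius. In the second case it is invariant under translations and equals
$\Had_\nu$ on polytopes.
\end{proof}

\subsection{Polytopes}

\begin{theorem}\label{poly}
Let $n\ge3$, and let $P,Q\subset\rn$ be polytopes with $|P|=|Q|$.
\begin{itemize}
\item[\rm(i)] $P$ and $Q$ are scissors congruent by orientation-preserving
isometries, with cells whose boundaries satisfy $(N_{n-1})$.
\item[\rm(ii)] Such a congruence by translations exists if and only if
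$\Had_\nu(P)=\Had_\nu(Q)$ for all $\nu$.
\end{itemize}
\end{theorem}

\begin{proof}
The necessity in (ii) follows from Proposition \ref{nec}. Let
$\xi_0:=[P]-[Q]$. For the sufficiency in (ii), put $\xi:=\xi_0$. For (i), put
\[
 \xi:=\xi_0-D_t\xi_0+D_{-t}\xi_0,\qquad t:=2^{-1/(n-1)},
\]
and note that $\Had_\nu(D_{\pm t}\xi_0)=\pm\frac12\Had_\nu(\xi_0)$. In both
cases Lemma \ref{ren-poly} applies to $\xi$ and gives a finite family $\cF$.
Let $\theta:=n-\frac32$, and take the cube $V$ from Proposition
\ref{exchange}.

By \eqref{ren}, for arbitrarily small $\lambda$ the element $\xi$ is the class
of a chain $\sum_{i\le b}D_\lambda z_i$ with $z_i\in\cF$ and
$b\le\lambda^{-\theta}$. For small $\lambda$, each of $P$ and $Q$ contains $b$
disjoint translates of $\lambda V$ in its interior. From the $i$-th cube in
$P$ remove the copy of $\lambda(V\setminus Z_i^-)$, and from the $i$-th cube
in $Q$ remove the copy of $\lambda(V\setminus Z_i^+)$. By Proposition
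\ref{exchange}, the closures of the removed sets are scissors congruent by
translations, with pieces of the required regularity.

The closures $P'$ and $Q'$ of the remaining sets are polytopes, and
$[P']-[Q']=\xi_0-\xi$. This is zero in case (ii), and a sum of terms
$[E]-[-E]$ in case (i). Proposition \ref{classical}(i) completes the proof.
\end{proof}

\subsection{Convex bodies}

\begin{theorem}\label{convex}
Let $n\ge3$, and let $A,B\subset\rn$ be compact convex sets with nonempty
interiors. Then $A$ and $B$ are scissors congruent by translations if and only
if $|A|=|B|$.
\end{theorem}

\begin{proof}
The necessity is clear, so let $|A|=|B|$.

{\em Step 1. Boundary parts.} Take a grid of cubes $I$ of small side $\delta$.
It dissects $A$ into a union $A_0$ of grid cubes and $O(\delta^{1-n})$ convex
cells $C=A\cap I$ with $I\cap\partial A\ne\emptyset$. Near each boundary
point, $A$ is the subgraph of a Lipschitz function for an open set of choices
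of the vertical direction. We choose a direction parallel to no facet of the
grid. By compactness, there exists $\Lambda$ independent of $\delta$ such that
each $C$ has, in suitable orthonormal coordinates, the form
\[
 C=\{x\in I:\ x_n\le u(x')\},\qquad
 I=\{x:\ u_-(x')\le x_n\le u_+(x')\},
\]
where $u$ and $u_\pm$ are $\Lambda$-Lipschitz on $\mathbb R^{n-1}$.

Let $I'$ be a cube of side $\sqrt n\,\delta$ containing the projection of $I$,
and put $a:=\min_{I'}u_--\delta$. Let $E_1$ and $E_2$ be the columns over $I'$
with bottom $a$ and with tops $u_-$ and $\max\{u_-,\min\{u_+,u\}\}$. Then
$E_2$ is dissected into the cells $E_1$ and $C$. Both columns are translates
of members of $\sqrt n\,\delta\,\mathcal E_\Lambda$.

For $k\in\{1,2\}$, let $R_k$ be the box over $I'$ with $|R_k|=|E_k|$. By Lemma
\ref{ren-col} and Proposition \ref{exchange} with $\theta:=n-\frac12$, there is
a cube $V_k$ of side $O(\delta)$ containing translates $\widetilde E_k$ and
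$\widetilde R_k$ such that
\begin{equation}\label{swap}
 \overline{V_k\setminus\widetilde E_k}\quad\text{and}\quad
 \overline{V_k\setminus\widetilde R_k}\quad
 \text{are scissors congruent by translations.}
\end{equation}
This is trivial if $E_k$ is itself a box. Treat $B$ in the same way.

{\em Step 2. Assembly.} Altogether we have $O(\delta^{1-n})$ cubes $V_k$ of
side $O(\delta)$. For small $\delta$ we can place disjoint translates of all
of them in $A_0$, and also in $B_0$. For a boundary part $C$ of $A$, remove the
following sets:
\[
\begin{array}{llll}
 \text{from }A:\quad & C\text{ and }\widetilde E_1,\qquad
   & V_1\setminus\widetilde E_1,\qquad & V_2\setminus\widetilde R_2;\\[2pt]
 \text{from }B:\quad & \widetilde E_2,
   & V_1\setminus\widetilde R_1, & V_2\setminus\widetilde E_2.
\end{array}
\]
By Step 1 and \eqref{swap}, the closures of corresponding entries are scissors
congruent by translations. For a boundary part of $B$, do the same with $A$
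and $B$ interchanged.

What remains of $A$ and $B$ are two polytopes of equal volume. Their classes
are integer combinations of classes of parallelotopes, namely of grid cubes
and of the $V_k$ and $R_k$. By Proposition \ref{classical}, they are scissors
congruent by translations. This completes the proof of Theorem \ref{convex}.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] By \cite{DHK}, Theorem \ref{convex} is false for $n=2$. The
assumption $n\ge3$ was essential in Section \ref{sec-cells}: trees in general
position are disjoint, and a totally disconnected compact set does not
separate the boundary of a cell.
\item[(ii)] The pieces in Theorem \ref{poly} are locally polyhedral away from
a totally disconnected compact set of dimension less than $n-1$. By Dehn's
theorem, this set cannot be empty for a cube and a regular tetrahedron. We do
not know whether in that case the pieces can be closures of Lipschitz domains.
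For a ball and a cube they cannot, by Proposition \ref{nec}(i).
\end{itemize}
\end{remark}

\end{document}
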